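\documentclass[a4paper,11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{mainthm}{Theorem \ref{thm:main}}
\numberwithin{equation}{section}

\begin{document}

\title[Chaotic maps which are not of Latt\`es type]{Chaotic uniformly quasiregular maps which are not of Latt\`es type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n \geq 3$, we construct a uniformly quasiregular self-map of $\S^n$ whose Julia set is the entire sphere and which is not a Latt\`es map. Hence the rigidity conjectured by Martin and Mayer fails even for maps with empty Fatou set. The map is a limit of deformations of an explicit branched cover, and its distortion is controlled by Nash--Kuiper corrugations.
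\end{abstract}

\maketitle

\section{Introduction}

\emph{Quasiregular} maps are the continuous maps $f$ between oriented Riemannian $n$-manifolds which lie in $W^{1,n}_{\mathrm{loc}}$ and satisfy $|Df|^n \leq K J_f$ almost everywhere for some $K$. A self-map is \emph{uniformly quasiregular} if one $K$ serves for all of its iterates. Its \emph{Fatou set} is the largest open set on which the iterates form a normal family, and the complement is its \emph{Julia set}. The map is \emph{chaotic} if its Fatou set is empty.

Chaotic examples are provided by the Latt\`es construction, which Mayer \cite{Mayer} extended to all dimensions. Following Kangasniemi \cite[Definition 1.4]{K1}, we call $F$ a \emph{Latt\`es map} if $F \circ h = h \circ A$. Here $h$ is a quasiregular map on $\R^n$ whose fibres are the orbits of a discrete group $\Gamma$ of Euclidean isometries, and $A$ is a linear conformal bijection with $A\Gamma A^{-1} \subset \Gamma$.

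On $\S^2$ there are many other chaotic rational maps. For $n \geq 3$, Liouville's theorem leads one to expect much more rigidity. The main result in this direction concerns \emph{conical points}. These are the points $x$ for which some sequence $y \mapsto F^{k_j}(x + \rho_j y)$ with $\rho_j \to 0$ converges on the unit ball to a non-constant map.

\begin{thm}[{Martin--Mayer \cite[Theorem 1.3]{MM}}]\label{thm:MM}
Let $n \geq 3$, and let $F \colon \S^n \to \S^n$ be a non-injective uniformly quasiregular map. If the conical points of $F$ form a set of positive measure, then $F$ is a Latt\`es map.
\end{thm}

Martin and Mayer conjectured that a Julia set of positive measure should suffice \cite[Conjecture 1.4]{MM}. In particular, every chaotic map in dimension $n \geq 3$ would be a Latt\`es map. The obstructions of \cite{K1} would then apply to all chaotic maps; see also \cite[Question 1.3]{K2}. Under additional expansion assumptions, rigidity was established by Ha\"issinsky--Pilgrim \cite[Section 4.4]{HP} and by Li--Pankka--Zheng \cite{LPZ}. On the other side, flexible constructions such as the conformal trap of Iwaniec--Martin \cite{IM}, or the recent example of Fletcher--Martin \cite{FM}, rely on an attracting basin.

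Our main result is that chaotic maps need not be Latt\`es maps.

\begin{thm}\label{thm:main}
For every $n \geq 3$ there exists a uniformly quasiregular map $F \colon \S^n \to \S^n$ of degree greater than one with the following properties.
\begin{enumerate}
\item The Julia set of $F$ is $\S^n$.
\item There is a set of positive measure whose images under $F^k$, $k \geq 1$, all omit a fixed open ball.
\end{enumerate}
In particular, $F$ is not a Latt\`es map.
\end{thm}

Both properties pass to iterates and to quasiconformal conjugates. By Theorem \ref{thm:MM}, almost no point is conical for $F$.

We outline the proof. A conformal trap bounds the distortion of the iterates by sending the non-conformal region of the map into a basin. We replace the basin by an infinite chain of balls $W_0, W_1, \ldots$, along which a set of positive measure is carried by M\"obius maps forever. A thin tube, which follows a dense curve, is gradually removed from the chain and returned to the rest of the sphere. This gives a chaotic quasiregular model $f$.

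Orbits of $f$ can return through the tube any number of times, so they accumulate distortion. However, the returning orbits concentrate near points, curves, and hypersurfaces, and near such sets distortion can be removed by a small diffeomorphism. The cost of doing so falls on other orbits, which are in turn corrected before they return. A limit of the resulting deformations of $f$ is the map $F$.

The removal of thin sets near a parabolic point is inspired by the planar constructions of Buff--Ch\'eritat \cite{BC} and Comerford \cite{Com}. The building blocks of $f$ are Mayer's power maps \cite{Mayer}. The corrections along hypersurfaces are those of Nash \cite{Nash} and Kuiper \cite{Kuiper}, and the final limit is modelled on Thurston's pullback iteration \cite{DH}.

\subsection{Structure of this paper}

Sections \ref{sect:corr} and \ref{sect:ext} contain the local tools. In Section \ref{sect:model} we construct the model $f$. In Section \ref{sect:dist} we correct the distortion of its iterates, and in Section \ref{sect:disp} we estimate how far the corrections move points. Theorem \ref{thm:main} is proven in Section \ref{sect:proof}.

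\section{Correction of conformal structures}\label{sect:corr}

We represent a conformal structure $\mu$ on a flat manifold by a positive definite matrix field of determinant one in Euclidean coordinates. Its \emph{dilatation} $H(\mu)$ is the square root of the ratio of its extreme eigenvalues. We call $\mu$ \emph{$L$-bounded} on a set if it is smooth near this set and satisfies $H(\mu) \leq L$ and $|\nabla \mu| \leq L$ on it.

\begin{lemma}\label{lem:local}
Let $\mu$ be a continuous conformal structure on an open set $U \subset \R^n$. Let $\Sigma \subset U$ be a smooth embedded open arc or the intersection of $U$ with a hyperplane, let $A \subset \Sigma$ be compact, and let $\eps > 0$. Then there is a compactly supported smooth diffeomorphism $\theta$ of $U$, moving points by less than $\eps$, such that
\[
H(\theta^*\mu) < 1+\eps \ \text{ on } A, \qquad H(\theta^*\mu) < (1+\eps)H(\mu) \ \text{ pointwise on } \Sigma.
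\]
If $\Sigma$ is an arc, the second inequality holds on all of $U$.

Moreover, for fixed $U, \Sigma, A, \eps$ and $L$, finitely many maps $\theta$ suffice for all $L$-bounded $\mu$. In particular, $\theta^*\mu$ is then $L'$-bounded with $L'$ independent of $\mu$.
\end{lemma}

\begin{proof}
By approximation, we may assume that $\mu$ is given by a smooth metric $g$. Let $g_0$ be the Euclidean metric, and let $\chi \in C_c^\infty(\Sigma, [0,1])$ equal $1$ on $A$.

We begin with an observation. Suppose that $P_s(z)$, for $s \in [0,1]$ and $z \in \Sigma$, is a smooth family of invertible matrices which fix $T_z\Sigma$ pointwise. Suppose also that $P_s(z) = \id$ if $s = 0$ or if $z$ is outside a compact set. For small $\delta$, choose a smooth function $s(\tau) \in [0,1]$ which is $1$ near $0$, vanishes for $\tau \geq \delta$, and satisfies $|\tau s'(\tau)| \leq \delta$. In a tubular neighborhood of $\Sigma$, put
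\begin{equation}\label{eq:logcut}
\theta(z+w) = z + P_{s(|w|)}(z)\,w, \qquad w \perp T_z\Sigma.
\end{equation}
Then $D\theta = P_{s(|w|)}(z) + O(\delta)$, and $D\theta = P_1$ on $\Sigma$. Thus $\theta$ is a compactly supported local diffeomorphism of $\R^n$, and hence a diffeomorphism.

Let $\Sigma$ be an arc with Euclidean unit tangent $v$. Along $\Sigma$, put
\[
g_s = (1-s\chi)g + s\chi\, g(v,v)\, g_0.
\]
The eigenvalues of $g_s$ lie between the extreme eigenvalues of $g$, and $g_s(v,v) = g(v,v)$. Applying the Gram--Schmidt process to a frame beginning with $v$, we find $P_s$ as above with $P_s^*g = g_s$. Then \eqref{eq:logcut} is the required map.

Let $\Sigma$ be a hyperplane. Along $\Sigma$, put $\tilde g = g + \chi^2(cg_0 - g)$, where $cg_0 > g$ on the support of $\chi$. Then $H(\tilde g) \leq H(g)$, and $H(\tilde g) = 1$ on $A$. On $T\Sigma$, the difference $\tilde g - g$ is a finite sum of terms $a^2\,d\xi^2$ with $a \in C_c^\infty(\Sigma)$ and $\xi$ linear.

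Kuiper's corrugation adds one such term to the induced metric of an embedded hypersurface, up to an arbitrarily small error. The perturbation is compactly supported and arbitrarily small in $C^0$, and it changes the differential by $O(\sup|a\,d\xi|)$; see \cite{Kuiper} and \cite[2.4.9]{Gromov}. We split the terms into small ones, so that each corrugation is a reparametrized normal graph and is therefore induced by an ambient diffeomorphism. We obtain a $C^0$-small compactly supported diffeomorphism $\theta_1$ for which $\theta_1^*g$ is as close as we wish to $\tilde g$ on $T\Sigma$.

Let $P_1$ fix $T\Sigma$ and take the positive unit normal of $\tilde g$ to that of $\theta_1^*g$. Let $\theta_2$ be given by \eqref{eq:logcut} with $P_s = (1-s)\id + sP_1$. Then $(\theta_1 \circ \theta_2)^*g$ is close to $\tilde g$ along $\Sigma$, as required.

Finally, for a fixed $\theta$ the conclusions are open conditions on $\mu$ under locally uniform convergence. The last claim therefore follows from the Arzel\`a--Ascoli theorem.
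\end{proof}

We also need a version which is uniform over hypersurfaces of arbitrary size.

\begin{lemma}\label{lem:wall}
Given $r, L > 0$, there exist $L', \eta > 0$ with the following property. Let $N$ be a flat $(n-1)$-manifold and $A \subset N$. Suppose that the balls of radius $r$ in $N \times \R$ centered on $A \times \{0\}$ are Euclidean, and that $\mu$ is $L$-bounded on their union $U$. Then there is a diffeomorphism $\theta$, supported within distance $r/20$ of $A \times \{0\}$ and moving points by less than $r/10$, such that $\theta^*\mu$ is $L'$-bounded on $U$. Furthermore, for $(x,t) \in U$ with $|t| \leq \eta$,
\[
H(\theta^*\mu)(x,t) \leq 2H(\mu)(x,0), \qquad\text{and}\qquad H(\theta^*\mu)(x,t) \leq 2 \ \text{ if } x \in A.
\]
\end{lemma}

\begin{proof}
Take a maximal $r/50$-separated subset of $A$. Divide it into $c(n)$ classes so that the balls of radius $r/20$ around the points of each class are disjoint. For one class after another, apply Lemma \ref{lem:local} in these balls, with the concentric closed discs of radius $r/50$ as the compact sets.

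After each class the structure is bounded in terms of $n$, $r$ and $L$, and its dilatation on $N \times \{0\}$ has grown pointwise by at most a factor $1+\eps$. For small $\eps$, we thus obtain both inequalities at $t = 0$ with $3/2$ in place of $2$. The gradient bound then provides $\eta$.
\end{proof}

\section{Power maps and their extensions}\label{sect:ext}

We call a closed set \emph{negligible} if its $(n-1)$-dimensional Hausdorff measure is zero. Such a set does not disconnect any domain. An orientation-preserving map is \emph{tame} if it is a branched cover which distorts lengths of paths by a bounded factor, and it is a smooth local diffeomorphism outside a negligible set. Tame maps are quasiregular. Compositions of tame maps are tame, as are inverses of tame homeomorphisms, and tame maps take compact negligible sets to negligible sets.

\subsection{The Zorich map}

Consider the group generated by the reflections of $\R^{n-1}$ in the hyperplanes $x_i \in 30\Z$. Let $X$ be the quotient of $\R^{n-1}$ by its orientation-preserving subgroup. The flat orbifold $X$ is the double of a cube, and it is singular along the faces of codimension two. Let $x \mapsto x^*$ exchange the two cubes.

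We put $Y = X \times \R$, and call its singular set the \emph{cone set}. The coordinate $t$ of $(x,t) \in Y$ is the \emph{height}, and $\{t = 0\}$ is the \emph{wall}.

Fix a bilipschitz homeomorphism $Z_0 \colon X \to \S^{n-1}$ with two further properties. First, it is smooth off the singular set, and $|D^2Z_0|$ is at most a constant divided by the distance to this set. Second, it conjugates $x \mapsto x^*$ and the reflections in the midplanes of the cube to the $n$ coordinate reflections.

To obtain $Z_0$, rescale the cube to $[-\pi/2,\pi/2]^{n-1}$ and map its two copies to the graphs of $\pm(\sum_i \cos^{-2}x_i)^{-1/2}$. These graphs bound a convex body, and we project them radially to the sphere. The resulting map is creased along the facets, where its one-sided derivatives differ by a matrix of rank one. Convex combinations of these derivatives are therefore uniformly nondegenerate. We remove the creases by mollifying symmetrically, at a small multiple of the distance to the singular set, and projecting again.

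The \emph{Zorich map} $Z(x,t) = \exp(t)Z_0(x)$ identifies $Y$ with $\R^n \setminus \{0\}$. We include the end $t = -\infty$ in sets of the form $\{t \leq t_0\}$, which thus become round balls.

Let $\Lambda$ be a large power of $4$. Multiplication by $\Lambda$ is well defined on $X$ and on $Y$. Consider the tame maps
\begin{equation}\label{eq:power}
Z(x,t) \mapsto Z(\Lambda x, b(t)),
\end{equation}
where $b$ is an increasing diffeomorphism of $\R$ with slope $1$ near $\pm\infty$. A \emph{power map for a round ball $B$} is a map \eqref{eq:power} composed on both sides with orientation-preserving M\"obius maps, of which the first takes $B$ to a ball centered at $0$. It is also a power map for the complementary ball, since $Z(x,t) \mapsto Z(x^*,-t)$ is M\"obius.

\subsection{Extension}

\begin{lemma}\label{lem:ext}
Let $n \geq 3$, and let $B_1, B_2, B_3 \subset \S^n$ be disjoint closed round balls. Suppose that one of the following holds.
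\begin{enumerate}
\item Each $p_i$ is a power map for $B_i$, and the balls $p_i(B_i)$ are disjoint.
\item Each $p_i$ is a power map for $B_i$ or an orientation-preserving M\"obius map, and the balls $p_i(B_i)$ coincide.
\end{enumerate}
Then there is a tame map $p \colon \S^n \to \S^n$ which equals $p_i$ near $B_i$ and satisfies $p^{-1}(\bigcup p_i(B_i)) = \bigcup B_i$.
\end{lemma}

\begin{proof}
We first prove the analogue of (1) in which the $p_i$ and $p$ are tame homeomorphisms and the $p_i(B_i)$ are round. Composing with a diffeomorphism, we may assume $p_i(B_i) = B_i$. Composing further with a diffeomorphism supported off $B_i$, we may assume that $p_i$ is the identity on a small ball outside $B_i$. Now conjugate $p_i$ by a diffeomorphism which is the identity near $B_i$ and expands this small ball. Then $p_i$ becomes supported in a small neighborhood of $B_i$, and we let $p$ be the composition of the three maps.

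Next, let $w(\tau,\vartheta,z) = (\tau,2\vartheta,z)$ be the winding map, in cylindrical coordinates. Doubling one coordinate of $X$ identifies exactly the orbits of an involution which $Z$ conjugates to a rotation by $\pi$. Hence in case (1) we can write
\[
p_i = \varphi_{i,N} \circ w \circ \cdots \circ w \circ \varphi_{i,0},
\]
where the $\varphi_{i,\nu}$ are tame homeomorphisms. At each occurrence of $w$, the image of $B_i$ is a ball centered on the axis. As $n \geq 3$, we can insert M\"obius maps commuting with $w$ so that these three balls are disjoint. Applying the first paragraph for each $\nu$ proves (1).

In case (2), let $B$ be the common image, and fix a slightly larger ball $B'$. Each $p_i$ embeds some small ball outside $B_i$ smoothly. After composing $p_i$ with a diffeomorphism supported off $B$, the image of this small ball is the complement of $B'$. Extend this embedding to a diffeomorphism $\varphi_i$ of $\S^n$. Then $p_i \circ \varphi_i^{-1}$ is the identity outside $B'$ and, we may assume, near $\partial B'$.

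Take a winding map of degree three whose branch values avoid $B'$. On the $i$th component of the preimage of $B'$, follow it by $p_i \circ \varphi_i^{-1}$. Up to precomposition with a diffeomorphism, this is the required map.
\end{proof}

\section{The model map}\label{sect:model}

We write $\beta = \Lambda^{-1/2}$, and denote by $C$ constants which are independent of $\Lambda$. A local diffeomorphism has \emph{bounded geometry} if its first two derivatives, and those of its local inverses, are bounded in terms of $n$ only. The construction also involves constants $r \in (0,1/100)$ and $\eps_0 \in (0,r/10)$. They are fixed in Section \ref{sect:dist} independently of $\Lambda$, and $\Lambda$ is then taken sufficiently large.

\subsection{A power map with a parabolic sheet}

The point $x_0 = (20,\ldots,20)$ of $X$ is fixed by $\Lambda$. We project $\R^n$ to $Y$ with the origin going to $(x_0,0)$. This projection commutes with $\Lambda$, and we use it to regard $B(0,10)$ as a subset of $Y$. For $y = (x,t) \in \R^n$, let $\bar y = (x,-t)$. Put
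\begin{gather*}
D = \{t \geq -2\} \setminus \bigl(B(-e_n/2,1/2) \cup \{|x|<1/2,\ t<-1/2\}\bigr),\\
J(y) = -4e_n + \bar y/|y|^2.
\end{gather*}
The M\"obius map $J$ takes $D \cap \{0<|y| \leq 1/2\}$ onto $\{t \leq -3\} \setminus B(-4e_n,2)$.

Fix a smooth embedding $\iota \colon D \setminus \{0\} \to \R^n$ which equals $J$ for $|y| \leq 1/2$, equals the identity for $|y| \geq 3$, and maps the remaining part into $B(0,9)$. To find $\iota$, we work symmetrically in a plane through the $t$-axis and then rotate. In this plane the remaining part is a quadrilateral. We map it onto a quadrilateral having the circular arcs $\{|y|=3,\ t \geq -2\}$ and $\{|y+4e_n|=2,\ t \leq -3\}$ as opposite sides.

By the smooth Schoenflies theorem in the same plane, the restriction of $\iota$ to $D \setminus B(0,1/(3\Lambda))$ extends to a diffeomorphism $\iota_\Lambda$ of $\R^n$ supported in $B(0,4\Lambda)$. On the \emph{M\"obius zone}
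\[
M = \{u = (x,t) : t \leq -3/\Lambda,\ 2/\Lambda \leq |u + 4e_n/\Lambda| \leq 3\}
\]
we have $\iota_\Lambda^{-1}(\Lambda u) = J^{-1}(\Lambda u)$. Let
\[
p = -(\beta+4\beta^2)e_n, \qquad I(u) = \beta\,\frac{\overline{u-p}}{|u-p|^2}.
\]
A computation shows that $I$ conjugates $u \mapsto J^{-1}(\Lambda u) - (2\beta+4\beta^2)e_n$ to the translation $\zeta \mapsto \zeta + e_n$.

Let $A$ be a similarity which is sufficiently close to this translation, depending on $\Lambda$. On $B(0,3/5)$, the M\"obius map $y \mapsto I^{-1}AI(J(y)/\Lambda)$ is then within $\beta/10$ of the translation by $-2\beta e_n$. It extends to a diffeomorphism $\omega_A$ supported in $B(0,1)$ and $O(\beta)$-close to the identity in $C^2$.

Fix also a homeomorphism $\psi$, smooth in the coordinate $Z$, which is the identity on $\{t \geq -1\}$ and maps $\{t \leq -2\} \cup \{|x| \leq 1/2,\ t \leq -1\}$ into $B(0,2)$. In the coordinate $Z$ this set is a ball with a radial cone attached, and $\psi$ shrinks the ball and pushes it out along the cone. Finally, let $b(t) = \Lambda t$ for $t \geq -5$, with slope $1$ near $-\infty$. We define $g = g_A$ on $Y$ by
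\[
g(u) = \begin{cases}
\psi\bigl(\omega_A(\iota_\Lambda^{-1}(\Lambda u))\bigr), & u \in B(0,5),\\
\psi(\Lambda x, b(t)), & u = (x,t) \notin B(0,5),
\end{cases}
\]
where in the first line we project to $Y$ before applying $\psi$. For $y \in B(0,2/5)$, we call $\Lambda^{-1}\iota_\Lambda(\omega_A^{-1}(y))$ the \emph{principal preimage} of $y$.

\begin{lemma}\label{lem:g}
The map $g$ has the following properties.
\begin{enumerate}
\item On $M$ we have $I \circ g = A \circ I$, and $g(M) \subset M \cup \{t \geq -\beta/2\}$. The set $\{t<-\beta/2\} \setminus M$ is mapped into $M$.
\item The principal preimage of a point of height at least $-3\beta/2$ lies in $M$.
\item Suppose that $g(u)$ has height at least $-1/25$, and that $u$ is not the principal preimage of a point of $B(0,1/4)$. Then near $u$, the map $g$ is multiplication by $\Lambda$ followed by a map of bounded geometry. The latter is the identity unless $|u| \leq 9/\Lambda$.
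\end{enumerate}
\end{lemma}

\begin{proof}
The conjugacy in (1) is the definition of $\omega_A$, and the inclusion follows from $g(M) \subset B(0,3/5)$. Let $D'$ be the complement of $\omega_A(D \setminus B(0,1/(3\Lambda)))$ in $\R^n$. A point of $\{t<-\beta/2\} \setminus M$ is sent into the projection of $D'$ before $\psi$ is applied, and $\psi$ maps this projection into $M$. This proves (1). Part (2) holds since $D' \subset \{t<-3\beta/2\}$.

For (3), note that $B(-e_n/2,1/2) = \{|y|^2 < -t\}$. Hence $\omega_A^{-1}$ maps $\{t \geq -1/25\} \setminus B(0,1/4)$ into $D \setminus B(0,1/5)$, where $\iota_\Lambda$ is the fixed map $\iota$.
\end{proof}

In the coordinate $\zeta = I(u)$, we shall use the sets
\[
E = \overline{B}(-e_n,1), \qquad O = \{\zeta_n < -1/2\} \cup \{|\zeta|>3\}.
\]
We have $|DI| = |I|^2/\beta$, and
\begin{equation}\label{eq:I}
\begin{gathered}
I(\{t \geq -\beta/2\}) \subset E, \qquad I^{-1}(\{|\zeta|>3\}) \subset M \cap \{t<-\beta/2\},\\
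I^{-1}(\{\dist(\zeta,O)<1/10\}) \subset B(0,4\beta) \cap \{t>-3\beta/2\}.
\end{gathered}
\end{equation}

\subsection{The dense curve}\label{subsect:curve}

We use a sequence of maps $g_j = g_{A_j}$ with $A_j = \sigma_{j+1}^{-1}\sigma_j$, where
\[
\sigma_j(\zeta) = \gamma(\tau_j) + s_jR(\tau_j)\zeta, \qquad \tau_0 = 0, \quad \tau_{j+1} = \tau_j + s_j.
\]
Here $\gamma \colon [0,\infty) \to \R^n$ is a smooth curve of unit speed, and $R(\tau) \in SO(n)$ is smooth with $R(\tau)e_n = -\gamma'(\tau)$. If we put $\kappa_j = \sigma_j \circ I$, then
\begin{equation}\label{eq:frame}
\kappa_{j+1} \circ g_j = \kappa_j \quad\text{on } M.
\end{equation}
In the coordinates $\kappa_j$, the points of $M$ thus stay at rest, while the small ball $E_j = \sigma_j(E)$ travels along $\gamma$.

The curve $\gamma$ is a concatenation of arcs $\gamma_0, \gamma_1, \ldots$ of length at least $1$, and $j_k$ denotes the first index for which $\tau_j$ is a parameter of $\gamma_k$. For a small $\eps = \eps(\Lambda)$ and a sequence $\delta_k \searrow 0$, we let
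\[
s_0 = \delta_0, \qquad s_{j+1} = \max\{(1-\eps)s_j,\ \delta_{k+1}\} \quad\text{for } j_k \leq j < j_{k+1}.
\]
The size $s_j$ decreases from $\delta_k$ to $\delta_{k+1}$ within distance $\delta_k/\eps$ of $\gamma(\tau_{j_k})$. Let $\Delta_k$ be the closed ball of radius $2\delta_k/\eps$ around this point.

The data are chosen recursively, starting from a segment $\gamma_0$ and a small $\delta_0$. Enumerate a countable basis of balls in $\R^n$, with each ball repeated infinitely often. Given $\gamma_0,\ldots,\gamma_k$ and $\delta_0, \ldots, \delta_k$, we make three choices in the following order.

\begin{enumerate}
\item[(i)] We choose $\gamma_{k+1}$ disjoint from $\Delta_k$, so that $\gamma_k \cup \gamma_{k+1}$ is embedded. We require that it meets the $k$th ball of the basis, unless that ball lies in $\Delta_k$.
\item[(ii)] We choose $r_k>0$, decreasing in $k$, so that the closed $3r_k$-neighborhood of $\gamma_{k+1}$ is a simply connected tube of volume less than $2^{-k}$ which is disjoint from $\Delta_k$.
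\item[(iii)] We choose $\delta_{k+1} < r_k/100$ small compared with the geometry of $\gamma_k \cup \gamma_{k+1}$ and of $R$. In particular, every $A_j$ is as close as we need to the translation by $e_n$, and $\Delta_{k+1}$ does not contain the final point of $\gamma_{k+1}$.
\end{enumerate}
In Section \ref{sect:dist} we also require $\gamma_{k+1}$ to avoid a negligible set and $\delta_{k+1}$ to be smaller. In Section \ref{sect:disp} we require $r_k$ to be smaller. Each of these conditions depends only on earlier choices.

For $j_k \leq j < j_{k+1}$ we have
\begin{equation}\label{eq:ahead}
E_i \subset \sigma_j(O) \qquad\text{whenever } j < i \leq j_{k+2}.
\end{equation}
Indeed, if $i-j \leq 10$, then $\sigma_j^{-1}(E_i)$ is close to $E - (i-j)e_n$. Otherwise $|\gamma(\tau_i)-\gamma(\tau_j)| \geq 6s_j$. This follows from (iii) if $s_j = \delta_{k+1}$ or $i \leq j_{k+1}$, and from $\gamma_{k+1} \cap \Delta_k = \emptyset$ in the remaining case. For the same reasons, the final point of $\gamma_{k+1}$ lies in $\sigma_j(O)$ for $j_k \leq j \leq j_{k+1}$. By (ii), we also have
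\begin{equation}\label{eq:small}
s_i \leq \delta_{k+1} \qquad\text{if } i>j_k \text{ and } \dist(E_i,\gamma_{k+1}) \leq 3r_k.
\end{equation}

\subsection{Assembly}

We next divide $\S^n = \R^n \cup \{\infty\}$ into \emph{pieces}. For a number $a \in (0,1)$, let
\[
T = \{|y| \geq 1\} \cup \{\infty\}, \qquad S = \{\exp(-\Lambda a) \leq |y| \leq 1\}, \qquad W_0 = S \cup T.
\]
Choose disjoint closed balls $Q$ and $C_0$ outside $W_0$, and let $V = \S^n \setminus (W_0 \cup Q \cup C_0)$. Let $\phi$ be the homothety taking $Q$ onto the closed unit ball, and let $q$ be its fixed point.

Let $S_0 \subset C_0$ be the closed concentric shell adjacent to $\partial C_0$ whose radii have ratio $\exp(a)$. In the ball surrounded by $S_0$, choose disjoint closed balls $W_1$ and $C_1$, and call the remainder $V_0$. Let $\lambda$ be the homothety taking $C_0$ onto $C_1$, let $c$ be its fixed point, and put
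\[
C_i = \lambda^i(C_0), \quad S_i = \lambda^i(S_0), \quad V_i = \lambda^i(V_0), \quad W_{i+1} = \lambda^i(W_1).
\]
The pieces are $V$ and the sets $V_i$, $S_i$, $W_j$. They cover $\S^n \setminus (Q \cup \{c\})$.

Define $\ell_0 = 1$, and for $j \geq 1$ let $\ell_j$ be the solution of linear growth of
\[
\Lambda\ell_j = \ell_{j+1} + 4\Lambda + (j+1)a + 2j.
\]
Then $4 \leq \ell_j \leq 4+j$. By continuity, we can choose $a \in (1/2,1)$ so that
\[
\Lambda\ell_0 = \ell_1 + 4 + a + \Lambda a.
\]

Composing $Z$ with homotheties, we identify each $S_i$ with $X \times [-a,0]$, and $W_j$ with $\{t \leq \ell_j\}$ for $j \geq 1$. We identify $\{t \leq \ell_0\}$ with $W_0$ by $(x,t) \mapsto Z(x^*,1-\Lambda a-t)$. These are the \emph{flat charts}. In particular, every $W_j$ contains a copy of the wall and of $M$.

We now choose homeomorphisms $\alpha_j$, $j \geq 1$, defined on $\{t \leq \Lambda\ell_{j-1}\}$, for which $\alpha_j \circ Z^{-1}$ is a smooth orientation-preserving embedding. On $\{t \leq \ell_j\}$, the map $\alpha_j$ is the chart of $W_j$. For $j \geq 2$, as the height increases further, $\alpha_j$ runs through
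\[
[V_{j-1} \cup C_j],\ S_{j-1},\ [V_{j-2} \cup W_{j-1}],\ S_{j-2},\ \ldots,\ [V_0 \cup W_1],\ S_0,
\]
so that its image is $C_0$. The map $\alpha_1$ runs through
\[
[V_0 \cup C_1],\ S_0,\ [V \cup Q],\ S,
\]
so that its image is the closed unit ball. On the shells, $\alpha_j \circ Z^{-1}$ is a homothety, and so $\alpha_j$ is an isometry in the flat charts.

Each set in brackets is the image of a \emph{block} $X \times [t_1,t_2]$. The first block of $\alpha_j$ has length $4\Lambda$ if $j \geq 2$, and all other blocks have length $2$. The lengths add up correctly by the choice of $\ell_j$ and $a$. The flat ball of radius $\eps_0$ around $(x_0,(t_1+t_2)/2)$ is called a \emph{hole}, and we require that $\alpha_j$ maps it by a similarity onto the ball named in the bracket. Such block maps exist by the isotopy extension theorem. Up to vertical translations and powers of $\lambda$, we use only four of them.

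Define a map $G$ on the pieces as follows.
\begin{itemize}
\item On $W_j$, let $G = \alpha_{j+1} \circ g_j$.
\item On $S_i$, let $G(x,t) = Z(\Lambda x,\Lambda t)$. This maps $S_i$ onto $S$.
\item On $V_0$, let $G \colon V_0 \to V$ be given by Lemma \ref{lem:ext}(1), continuing $G$ from $W_1$ and $S_0$ and $\phi^{-1} \circ G$ from $S_1$. On $V_i$, use this map precomposed with $\lambda^{-i}$.
\item On $V$, let $G \colon V \to T$ be given by Lemma \ref{lem:ext}(2), continuing $G$ from $W_0$ and $S_0$ and $\phi$ from $Q$.
\end{itemize}
Lemma \ref{lem:ext} applies because the maps being continued, other than $\phi$, agree with power maps near the relevant spheres. Finally, we define the \emph{model map}
\[
f = \begin{cases}
\phi & \text{on } Q,\\
G & \text{on } W_0 \cup V,\\
\phi^{-i} \circ G & \text{on } S_i \cup V_i \cup W_{i+1},
\end{cases}
\qquad f(c) = q.
\]
The formulas agree on common boundaries, and their dilatations are uniformly bounded. Thus $f$ is a quasiregular self-map of $\S^n$. Its degree is $2\Lambda^{n-1}+1$.

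\subsection{Orbits}

A \emph{visit} of $x \in \S^n$ is a time $m \geq 0$ for which $f^m(x)$ lies in a piece. A \emph{step} is the passage from one visit to the next. It is given by $G$, followed by a power of $\phi$ if $G$ lands in $Q$. A step starting in a copy of $M$ is a \emph{M\"obius step}. The \emph{position} of a visit to $u \in W_j \cap B(0,5)$ is $\kappa_j(u)$; by \eqref{eq:frame}, M\"obius steps preserve it.

The \emph{core} consists of the shells $S_i$ and the sets $\{t \geq -\beta/2\} \subset W_j$. The \emph{slab} of $W_j$ is $\{|t| \leq 3r\}$. A visit is
\begin{itemize}
\item \emph{fresh} if it is the first visit, or if the preceding step passed through a hole;
\item \emph{principal} if it is to a point $y \in B(0,2/5) \subset W_j$ and the preceding visit was to the principal preimage of $y$ in $W_{j-1}$;
\item \emph{regular} if it is to the core or to a slab, and is not a principal visit to $B(0,1/4)$.
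\end{itemize}

\begin{lemma}\label{lem:orbit}
Every orbit has the following properties.
\begin{enumerate}
\item A regular visit which is not fresh is preceded by a visit to the core. In flat charts, the step between them is multiplication by $\Lambda$ followed by a map of bounded geometry, which is an isometry unless the earlier visit is to $\overline{B}(0,9/\Lambda)$ in some $W_j$. If the later visit is to the slab of $W_j$ with $j \geq 1$, or if the earlier one is to $W_0$, then the earlier one has $|t| \leq 12/\Lambda$.
\item After a visit outside the core, the orbit reaches a copy of $M$ within three steps. It then takes only M\"obius steps until it returns to the core, and such a return is principal.
\item A principal visit to the core of $W_i$ has position in $E_i$, and it ends a string of M\"obius steps starting in some $W_j$ with $j<i$. The earlier visits of the string are to $I^{-1}(O)$, and all but the first are principal. Either $j = j_k$ with $j_{k+1}<i \leq j_{k+2}$, or the first visit is not principal and the string contains no such index $j_k$.
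\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from Lemma \ref{lem:g}(3) and the definition of $G$. For its last claim, note that $\alpha_1$ reaches the wall of $W_0$ at height $\ell_1+5+a \leq 11$.

For (2), the steps lead from $V_i$ to $V$ and from $V$ to $T$, after which Lemma \ref{lem:g}(1) applies. The return is not fresh, and therefore by (1) it is not regular.

For (3), the position lies in $E_i$ by \eqref{eq:I}. By Lemma \ref{lem:g}(2), the preceding step is a M\"obius step, and by \eqref{eq:ahead} it starts in $I^{-1}(O)$. If that visit is principal, \eqref{eq:I} allows us to repeat the argument. We stop at the first visit which is not principal or whose index is the $j_k$ in the statement. The process ends since visits to $W_0$ are not principal.
\end{proof}

\section{Distortion of the iterates}\label{sect:dist}

We construct quasiconformal homeomorphisms $\Theta_0, \Theta_1, \ldots$ of $\S^n$, and put
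\[
\Phi_0 = \id, \qquad \Phi_{l+1} = \Phi_l \circ \Theta_l, \qquad h_m = f^m \circ \Phi_{2m}^{-1}.
\]
Let $\mu_l$ be the pullback of the standard conformal structure by $\Phi_l$, so that $\mu_{l+1} = \Theta_l^*\mu_l$. The maps $\Theta_{2m}$ and $\Theta_{2m+1}$ are the \emph{corrections at time $m$}.

At time $m$, we measure $H(\mu_l)$ and $|\nabla\mu_l|$ at $x$ in a metric pulled back by $f^m$. We use the flat metric if $f^m(x)$ lies in some $S_i$ or $W_j$, and the Euclidean metric otherwise. A point over the cone set is \emph{folded} if the pulled back flat metric is singular there. Let $\rho$ be the minimum of $1$ and the distance to the folded points in this metric.

\begin{prop}\label{prop:dist}
The model and the corrections can be chosen so that, for a constant $K$ and all $m$, the structures $\mu_{2m}$ and $\mu_{2m+1}$ have dilatation at most $K$ almost everywhere at time $m$. In particular, the maps $h_m$ are quasiregular with a common dilatation bound.
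\end{prop}

The rest of this section is the proof.

\subsection{Constants}

We say that a structure is \emph{$L$-controlled} at a visit if $f^m$ is locally an orbifold covering of $Y$ there, and if away from folded points the structure is smooth with $H \leq L$ and $\rho|\nabla\mu| \leq L$. The local groups of $Y$ consist of involutions, so small balls of radius less than $\rho$ are then Euclidean. We prove by induction on $m$ that $\mu_{2m}$ satisfies the following at time $m$.

\begin{enumerate}
\item[(a)] At a regular visit it is $K_2$-controlled. If moreover the visit is to the slab of $W_j$ with $j \geq 1$, it is $K_1$-controlled, and if $\rho \leq 4r$, it is $K_0$-controlled.
\item[(b)] At a principal visit to the core, $f^m$ is a local homeomorphism, and the structure is smooth with $H \leq 4$ and $|\nabla\mu| \leq C(n)/\beta$.
\end{enumerate}

The constants are chosen in the following order.
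\begin{itemize}
\item The constant $r = r(n)$ is small, as specified in Section \ref{sect:disp}.
\item Consider a $2$-bounded structure on the unit ball, read in a flat chart of a ball or shell contained in the unit ball. By the properties of $Z_0$, it is $K_0$-controlled for some $K_0 = K_0(n) \geq 4$.
\item A map of bounded geometry takes $2K_0$-bounded structures to $K_1$-bounded ones, for some $K_1 \geq 2K_0$.
\item We let $K_2 \geq K_1$ exceed the constant $L'$ of Lemma \ref{lem:wall} for $L = K_1/r$.
\item We let $\eta < r/10$ be valid in Lemma \ref{lem:wall} both for $L = K_1/r$ and for $L = K_2/r$.
\item By Lemma \ref{lem:local}, applied to a short arc, a $K_2$-bounded structure on $B(0,r/20)$ can be corrected to have $H<3/2$ at the center, with a uniform gradient bound. We take $\eps_0$ so small that the result is $2$-bounded once $B(0,\eps_0)$ is rescaled to the unit ball, and smaller than a constant depending on $n$ which appears in Section \ref{sect:disp}.
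\end{itemize}
None of these depends on $\Lambda$. We now take $\Lambda$ large; in particular, $4\beta<\eta$.

\subsection{The corrections}

Each $\Theta_l$ is supported near a set $\Sigma_l$, which we call its \emph{seam}.

\emph{Walls.} Let $\Sigma_{2m}$ consist of the points which at time $m$ visit the wall of some $W_j$, excluding principal visits to $B(0,3/10)$. All points within distance $3r$ of $\Sigma_{2m}$ make regular visits. By (a), we may apply Lemma \ref{lem:wall} with $A = \Sigma_{2m} \cap \{\rho \geq 3r\}$. We use $L = K_1/r$ over $W_j$ for $j \geq 1$, and $L = K_2/r$ over $W_0$. This defines $\Theta_{2m}$.

Points of the wall which are not in $A$ have $H \leq K_0$, by (a) and (b). Hence at a visit to the core, $\mu_{2m+1}$ satisfies
\begin{equation}\label{eq:after}
\begin{gathered}
H \leq 2K_0 \ \text{ on } \{|t| \leq \eta\} \subset W_j, \qquad H \leq K_2 \ \text{ outside } W_0,\\
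H \leq C, \qquad |\nabla\mu| \leq \max\{K_0/\rho,\ C/\beta\}.
\end{gathered}
\end{equation}
Nothing is changed where $\rho \leq 2r$. At a visit to $B(0,4\beta) \subset W_j$ which is not principal, we have
\begin{equation}\label{eq:reset}
H(\mu_{2m+1}) \leq 2, \qquad |\nabla\mu_{2m+1}| \leq C.
\end{equation}

\emph{Holes.} The first part of $\Sigma_{2m+1}$ consists of the points $x$ with $f^m(x) \in W_j$ for which $g_j(f^m(x))$ is the center of a hole. Near each such point we use $g_j \circ f^m$ as a coordinate, and apply the correction described in the choice of $\eps_0$.

\emph{Tubes.} The second part of $\Sigma_{2m+1}$ consists of the points which at time $m$ visit some $W_{j_k}$ with position on $\gamma_{k+1}$. On each sheet we use the position as a coordinate. We apply Lemma \ref{lem:local} to a slight extension of $\gamma_{k+1}$, in the $r_k/20$-neighborhood of $\gamma_{k+1}$, with error less than $\min\{2^{-k-1}, r_k/10\}$.

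These two kinds of corrections have disjoint supports, and together they form $\Theta_{2m+1}$. By \eqref{eq:I}, tube corrections do not affect visits to the core. We verify below that the required bounds hold for both kinds.

\subsection{The induction}

Suppose that the corrections at all times before $m$ are defined, and that (a) and (b) hold at these times.

\emph{Proof of (a).} At a fresh visit the structure is $K_0$-controlled. For a first visit this is because no correction has acted, and otherwise it follows from the hole correction and the choice of $\eps_0$.

For other regular visits we combine Lemma \ref{lem:orbit}(1) with \eqref{eq:after}. Multiplication by $\Lambda$ preserves $H$, divides the gradient by $\Lambda$, and replaces $\rho$ by $\min\{1,\Lambda\rho\}$. Since $C/(\beta\Lambda) = C\beta \leq 1$, it yields $\rho|\nabla\mu| \leq K_0$. The map of bounded geometry is nontrivial only where the earlier visit had $H \leq 2K_0$, and there the result is $K_1$-controlled. The earlier visit also had $H \leq 2K_0$ if it was to $W_0$, or if the present visit is to the slab of $W_j$ with $j \geq 1$. In all other cases it had $H \leq K_2$. Finally, if now $\rho \leq 4r$, then earlier $\rho \leq 4r/\Lambda$, so no correction took place and the bound $K_0$ persists.

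The same computation, applied to the step which starts at time $m$, shows that $\mu_{2m+1}$ is $K_2$-bounded within distance $3r$ of the center of each hole. Here we use that the holes of $\alpha_1$ lie below height $11$. Hence the hole corrections at time $m$ are defined once (b) is known.

\emph{Proof of (b).} Consider the string of Lemma \ref{lem:orbit}(3), with the position as coordinate. We shall choose $\delta_{k+1}$ so that after a tube correction in $W_{j_k}$,
\begin{equation}\label{eq:tube}
\begin{aligned}
|\nabla\mu| &\leq 1/\delta_{k+1} && \text{within distance } 3r_k \text{ of } \gamma_{k+1},\\
H &\leq 2 && \text{within distance } 4\delta_{k+1} \text{ of } \gamma_{k+1}.
\end{aligned}
\end{equation}

If the string starts at $j_k$ with $j_{k+1}<i \leq j_{k+2}$, then \eqref{eq:tube} gives $H \leq 2$ and $|\nabla\mu| \leq 1/s_i$. Otherwise it starts with a visit to $I^{-1}(O) \subset W_j$ which is not principal. Since $|\zeta| > 1/2$ on $O$, the estimate \eqref{eq:reset} gives $H \leq 2$ and
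\[
|\nabla\mu| \leq (C(n) + C\beta)/s_j \leq (C(n)+1)/s_i.
\]

After this, at most one correction affects the point before the string ends, namely a tube correction at the index $j_{k'}$ with $j_{k'}<i \leq j_{k'+1}$. It at most doubles $H$, and it preserves the gradient bound by \eqref{eq:small} and \eqref{eq:tube}. Returning to the flat chart, where $|DI| \leq 4/\beta$ on the core, we obtain (b).

\emph{The global bound.} Take any visit, and go back to the last visit which was regular, fresh, or to the core. There the dilatation is bounded, also after wall and hole corrections. By Lemma \ref{lem:orbit}(2), the orbit has since taken at most four steps, followed by M\"obius steps. The first four steps have uniformly bounded dilatation. No further wall or hole correction occurs, and the tube corrections multiply $H$ by at most $\prod_k(1+2^{-k-1})<3$. This gives a bound $K$ which does not depend on the choices in Section \ref{subsect:curve}. Between visits only similarities are applied, so the bound holds at all times.

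\emph{The tube corrections.} It remains to obtain \eqref{eq:tube} uniformly in $m$. Consider a visit to $M \subset W_j$ which does not result from a M\"obius step. If its height exceeds $-3\beta/2$, then it is regular by Lemma \ref{lem:g}(2). In any case it lies at most four steps after a visit which is regular, fresh, or to the core. At that visit we have gradient bounds away from the cone set.

We regard a step into $V$ or $V_i$ through a block as starting in that block, where the same kind of bounds hold. Then, up to powers of $\lambda$, the steps in question involve only finitely many tame maps: the four block maps, the restrictions of $G$ to $S_0$, $V_0$ and $V$, multiplication by $\Lambda$, and $g_0,\ldots,g_{j-1}$.

Hence there is a compact negligible set $N_j \subset M \cap \{t \leq -3\beta/2\}$ such that at all these visits to $M \setminus N_j$, the map $f^m$ is a local homeomorphism and the structure is smooth. The gradient is bounded locally uniformly on $M \setminus N_j$. Neither $N_j$ nor the bounds depend on $m$, on the sheet, or on $g_i$ for $i \geq j$.

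We require that $\gamma_{k+1}$ avoids the negligible set
\[
\bigcup_{j \leq j_k} \kappa_j(N_j).
\]
This is possible, since its initial point lies outside this set. Indeed, that point is the final point of $\gamma_k$. It avoids the terms with $j \leq j_{k-1}$ by the choice of $\gamma_k$. It avoids the others because it lies in $\sigma_j(O)$, which is disjoint from $\kappa_j(N_j)$ by \eqref{eq:I}. We take $r_k$ so small that the closed $3r_k$-neighborhood of $\gamma_{k+1}$ also avoids the set.

M\"obius steps preserve the position, and earlier tube corrections come from finite families. Therefore, at all times, the sheets over this neighborhood in $W_{j_k}$ are unbranched, and their structures are $L_k$-bounded for a constant $L_k$ determined by earlier choices. By the last part of Lemma \ref{lem:local}, the tube corrections are defined, and \eqref{eq:tube} holds if $\delta_{k+1}$ is small enough.

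Finally, for fixed $l$ the corrections over the different $W_j$ have disjoint supports and uniformly bounded dilatation, and the $W_j$ shrink to $c$. Hence $\Theta_l$ is a quasiconformal homeomorphism. This completes the induction and the proof of Proposition \ref{prop:dist}. \qed

\section{Displacement of points}\label{sect:disp}

Near the seam $\Sigma_l$, let $d_l$ be the length metric in which the correction was made, divided by $r$ for walls and holes and by $r_k$ for tubes. Let $B_l(x,s)$ denote its balls. We say that $x$ is \emph{near} $\Sigma_l$ if $d_l(x,\Sigma_l)<2$, and that $x$ \emph{hits} $\Sigma_l$ if $d_l(x,\Sigma_l)<1/10$. Thus $\Theta_l$ moves only points which hit $\Sigma_l$, and it moves them by at most $1/10$ in $d_l$.

We also give each piece a length metric. It is the flat metric on $S_i$, the flat metric multiplied by $\min\{1,\exp(t+\Lambda)\}$ on $W_j$, the Euclidean metric on $V$, and the Euclidean metric pulled back by $\lambda^{-i}$ on $V_i$. We fix $r = r(n)$ so small that a path of length at most $r$ in a piece has spherical length at most $1/100$, as do its images under $\phi^{-i}$ if it lies in the unit ball. Going backwards through a hole multiplies lengths by at most $C(n)\eps_0$, which we may assume to be less than $1/10$.

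\begin{lemma}\label{lem:contract}
Suppose that $x$ is near $\Sigma_{l'}$.
\begin{enumerate}
\item If $x$ is near $\Sigma_l$ with $l<l'$, then $B_{l'}(x,1) \subset B_l(x,1/10)$.
\item If $2m \leq l'$, then $f^m(B_{l'}(x,1))$ lies within spherical distance $1/100$ of $f^m(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a path from $x$ of $d_{l'}$-length at most $1$, and follow its images backwards in time. We stop when $x$ is next near a seam, or at time $0$. By induction, it suffices to show that the path has length at most $r$ at the visits along the way, and normalized length at most $1/10$ at that seam. Call the path \emph{short} at a visit if the visit is to the core and the length there is at most $\beta^{3/2}$. A short path satisfies the required bound for a wall seam.

Suppose that the path is short at some visit. There are three cases.
\begin{itemize}
\item The visit is fresh. Then either there is no earlier visit, or $x$ hits the seam of the preceding hole, where the length is at most $r/10$.
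\item The visit is regular and not fresh. By Lemma \ref{lem:orbit}(1), the length at the preceding visit is smaller by a factor $C/\Lambda$, so the path is again short.
\item The visit is a principal visit to $W_i$. In the coordinate $I$ the length is at most $5\beta^{1/2}$, and in the position coordinate it is at most $5\beta^{1/2}s_i$. The latter is constant along the string of Lemma \ref{lem:orbit}(3). Since $s_j \geq s_i$ for $j<i$, the flat lengths along the string are at most $C\beta^{3/2}$. If $x$ is near a tube seam in $W_{j_k}$ during the string, then by \eqref{eq:small} the length there is at most $\delta_{k+1}<r_k/10$. At the first visit of the string, $x$ hits a wall seam or a tube seam, so we stop there at the latest.
\end{itemize}

It remains to begin the process. For a hole seam, the path has length at most $Cr/\Lambda$ in $W_j$, so it is short. For a wall seam the visit is regular. Either it is fresh and the first case applies, or the path is short at the preceding visit.

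For a tube seam in $W_{j_k}$, Lemma \ref{lem:orbit}(2) shows that at most $j_k+4$ steps lead back to a visit which is fresh or to the core. As in Section \ref{sect:dist}, these steps involve finitely many tame maps, all chosen before $r_k$. Hence all lengths encountered are at most $L_k'r_k$, where $L_k'$ is independent of $r_k$. We take $r_k$ so small that this is less than $\beta^{3/2}$ and, if $k \geq 1$, less than $r_{k-1}/10$. We also take it so small that a path crossing the boundary of a piece stays in a collar where the same formulas hold.
\end{proof}

\begin{lemma}\label{lem:move}
Let $l \leq l'$, and put $\Psi = \Phi_{l'}^{-1} \circ \Phi_l$.
\begin{enumerate}
\item If $x$ is near $\Sigma_l$, then $d_l(x,\Psi(x)) \leq 1/5$.
\item If $x$ hits $\Sigma_l$, then $B_l(x,1/2) \subset \Psi(B_l(x,3/4))$.
\item If $2m \leq l'$, then the spherical distance between $f^m \circ \Phi_{l'}^{-1}$ and $h_m$ is everywhere at most $1/100$.
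\end{enumerate}
\end{lemma}

\begin{proof}
The map $\Psi$ applies $\Theta_l^{-1}, \ldots, \Theta_{l'-1}^{-1}$ in this order. We prove (1) by induction on $l'-l$. The point $x' = \Theta_l^{-1}(x)$ is near $\Sigma_l$, and $d_l(x,x') \leq 1/10$. Suppose that $x'$ is next moved by $\Theta_{l''}^{-1}$. Then the induction hypothesis and Lemma \ref{lem:contract}(1) give
\[
\Psi(x) \in B_{l''}(x',1) \subset B_l(x',1/10).
\]

For (2), apply (1) to all points of the closure of $B_l(x,3/4)$. The connected set $B_l(x,1/2)$ contains $\Psi(x)$ and avoids $\Psi(\partial B_l(x,3/4))$, which gives the inclusion.

For (3), consider the first correction of index at least $2m$ which moves the point $\Phi_{2m}^{-1}(z)$, and apply (1) and Lemma \ref{lem:contract}(2).
\end{proof}

The next two lemmas concern only the model map.

\begin{lemma}\label{lem:dense}
For every $l_0$, the points which hit some $\Sigma_l$ with $l \geq l_0$ are dense.
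\end{lemma}

\begin{proof}
Suppose that a nonempty open set $U$ contains no such point. Take $x \in U$ outside the countable set of iterated preimages of $q$. We claim that all late steps of $x$ are M\"obius steps.

Each string in Lemma \ref{lem:orbit}(3) begins with a hit, and a given visit begins only finitely many such strings. Hence $x$ makes only finitely many principal visits to the core. Its late steps also avoid the holes. Its late visits to the core are therefore to the shells $S_i$, or to points of the $W_j$ of height at least $r/10$.

Along the chain these heights are multiplied by $\Lambda$, whereas $\ell_j \leq 4+j$. Moreover, each $S_i$ is mapped into $W_0$, and the part $\{t \geq r/10\}$ of $W_0$ is mapped out of the core. So the orbit cannot remain in the core, and Lemma \ref{lem:orbit}(2) proves the claim.

By Baire's theorem, some nonempty open subset of $U$ takes only M\"obius steps from a common visit on. Its positions form an open set, which meets $\gamma_{k+1}$ for arbitrarily large $k$. The corresponding points hit tube seams, which is a contradiction.
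\end{proof}

\begin{lemma}\label{lem:cover}
If $x$ hits $\Sigma_l$, then $f^m(B_l(x,1/2)) = \S^n$ for all large $m$.
\end{lemma}

\begin{proof}
The images of a neighborhood of $q$ eventually contain the closed unit ball, and then all of $\S^n$. As $f(c) = q$, it suffices to reach $c$ or $q$. The ball $B_l(x,1/2)$ contains a ball of radius $2/5$ centered on $\Sigma_l$.

For a hole seam, the image of this ball contains $Q$, some $C_i$, or some $W_i$ with $i \geq 1$. We have $q \in Q$, $c \in C_i$, and $G(W_i) = C_0$, so this case is done.

For the other seams, some image contains a ball of radius $\beta/4$ centered on the wall of some $W_i$. This is clear for a wall seam. For a tube seam in $W_{j_k}$, the positions cover a ball $E_i$ with $j_{k+1}<i \leq j_{k+2}$. By \eqref{eq:I}, \eqref{eq:ahead} and Lemma \ref{lem:g}(2), the successive principal preimages of $B(0,\beta/4) \subset W_i$ lie in $M$ down to $W_{j_k}$, and their positions lie in $E_i$.

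Outside $B(0,9/\Lambda)$, the map $g_i$ is multiplication by $\Lambda$ on $\{t \geq 0\}$. Hence the next image contains $X \times [0,1] \subset W_{i+1}$. The height of this cylinder is then multiplied by $\Lambda$ at each step, until it covers $X \times [0,\ell_j]$ in some $W_j$. The following image contains $c$.
\end{proof}

\begin{prop}\label{prop:exact}
For every open ball $B \subset \S^n$, we have $f^m(\Phi_l^{-1}(B)) = \S^n$ whenever $l$ and $m$ are sufficiently large.
\end{prop}

\begin{proof}
For each $l_0$, the set of $z$ for which $\Phi_l^{-1}(z)$ hits $\Sigma_l$ for some $l \geq l_0$ is open. It is dense by Lemma \ref{lem:dense}, since a point is not moved before its first hit. By Baire's theorem, there is $z \in B$ for which $x_l = \Phi_l^{-1}(z)$ hits $\Sigma_l$ for infinitely many $l$. For these $l$, put
\[
U_l = \Phi_l(B_l(x_l,1)), \qquad U_l' = \Phi_l(B_l(x_l,3/4)).
\]
Let $l<l'$ be two such indices. By Lemmas \ref{lem:move}(1) and \ref{lem:contract}(1), we have $B_{l'}(x_{l'},1) \subset B_l(x_l,1/2)$. Hence $U_{l'} \subset U_l'$ by Lemma \ref{lem:move}(2).

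The ball $B_l(x_l,1)$ is a ball in a flat orbifold, and by Proposition \ref{prop:dist} the map $\Phi_l$ is uniformly quasiconformal on it. Transporting a radial cutoff, we obtain a function of uniformly bounded $n$-energy which is $1$ on $U_l'$ and $0$ outside $U_l$.

The gradients of these functions have essentially disjoint supports. The average of the first $N$ of them therefore has energy $O(N^{1-n})$. It vanishes on a fixed open set, and it equals $1$ on all later $U_l$. These sets are connected, so their diameters tend to zero by the standard lower bound for conformal capacity.

Thus $U_l \subset B$ for some such $l$. By Lemma \ref{lem:move}(2), the set $\Phi_{l'}^{-1}(B)$ contains $B_l(x_l,1/2)$ for all $l' \geq l$. The claim follows from Lemma \ref{lem:cover}.
\end{proof}

\begin{lemma}\label{lem:slow}
The maps $\Phi_{l+1} \circ \Phi_l^{-1}$ converge uniformly to the identity.
\end{lemma}

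\begin{proof}
Suppose not. Then for infinitely many $l$ there is a point $x_l$ for which $\Phi_l(x_l)$ and $\Phi_l(\Theta_l(x_l))$ are a definite distance apart. Since $x_l$ lies in the support of $\Theta_l$, the ball $B_l(x_l,1)$ is Euclidean, and $\Phi_l$ is uniformly quasiconformal on it.

The ring between $\Phi_l(\overline{B}_l(x_l,1/10))$ and the complement of $\Phi_l(B_l(x_l,1))$ has bounded capacity, and its inner continuum has definite diameter. Hence the outer continuum is either small or at a definite distance from the inner one. In both cases $\Phi_l(B_l(x_l,1))$ contains a ball of definite radius, and along a subsequence it contains a fixed ball $B$. For $m = \lfloor l/2 \rfloor$, the set $f^m(\Phi_l^{-1}(B))$ then lies in a single $W_j$. This contradicts Proposition \ref{prop:exact}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sect:proof}

We now pass to the limit. For convenience, we repeat the statement.

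\begin{mainthm}
For every $n \geq 3$ there exists a uniformly quasiregular map $F \colon \S^n \to \S^n$ of degree greater than one with the following properties.
\begin{enumerate}
\item The Julia set of $F$ is $\S^n$.
\item There is a set of positive measure whose images under $F^k$, $k \geq 1$, all omit a fixed open ball.
\end{enumerate}
In particular, $F$ is not a Latt\`es map.
\end{mainthm}

\begin{proof}
Consider the quasiregular maps
\[
F_{m,k} = \Phi_{2m} \circ f^k \circ \Phi_{2m+2k}^{-1} = F_{m,1} \circ F_{m+1,1} \circ \cdots \circ F_{m+k-1,1}.
\]
We have $h_m \circ F_{m,k} = h_{m+k}$. By Proposition \ref{prop:dist} and the chain rule, all $F_{m,k}$ are therefore $K'$-quasiregular for a single $K'$. Lemma \ref{lem:move}(3), applied at the times $0$ and $k$, gives
\begin{equation}\label{eq:close}
\dist(F_{m,k}(z),h_k(z)) \leq 1/50 \qquad\text{for all } z \in \S^n.
\end{equation}

By \eqref{eq:close}, every point has a neighborhood which all $F_{m,1}$ map into one small ball. Bounded families of $K'$-quasiregular maps are normal, and their limits are $K'$-quasiregular; see \cite[Chapters III and VI]{Rickman}. Hence a subsequence of $F_{m,1}$ converges uniformly to a map $F$, and $\deg F = \deg f > 1$.

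Next, we have
\[
F_{m+1,1} = (\Phi_{2m+2} \circ \Phi_{2m}^{-1}) \circ F_{m,1} \circ (\Phi_{2m+2} \circ \Phi_{2m+4}^{-1}).
\]
By Lemma \ref{lem:slow}, it follows that $F_{m+i,1} \to F$ along the same subsequence for every fixed $i$. Thus $F_{m,k} \to F^k$. Consequently, $F$ is uniformly quasiregular, and \eqref{eq:close} holds with $F^k$ in place of $F_{m,k}$.

Let $B$ be any open ball. By Proposition \ref{prop:exact}, $h_k(B) = \S^n$ for all large $k$. Hence $F^k(B)$ has diameter greater than $1$ for all large $k$. The iterates of $F$ are therefore not equicontinuous at any point, which proves (1).

For (2), note that the balls $\sigma_j(\overline{B}(0,3))$ and the $3r_k$-neighborhoods of the arcs $\gamma_{k+1}$ together cover a set of finite volume in $\R^n$. Let $P \subset W_0$ be the set of points whose position lies outside this set. Then $P$ has positive measure.

By \eqref{eq:I} and \eqref{eq:frame}, a point $x \in P$ takes only M\"obius steps, and its visits after time $0$ are principal visits to $B(0,4\beta)$. It is thus fixed by $\Theta_l$ for all $l \geq 1$, and $f^k(x)$ lies in the unit ball for all $k \geq 1$. For $z = \Phi_1(x)$ we obtain $h_k(z) = f^k(x)$. Hence $F^k(z)$ stays within spherical distance $1/50$ of the unit ball, and so omits a fixed ball around $\infty$. As $\Phi_1$ is quasiconformal, $\Phi_1(P)$ has positive measure. This proves (2).

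Finally, suppose that $F$ is a Latt\`es map, with $F \circ h = h \circ A$ and group $\Gamma$. Since $F$ is not injective, $A$ is expanding \cite[Lemmas 3.1 and 4.2]{K1}. If $\Gamma$ were not cocompact, the Julia set would have measure zero \cite[Section 5]{K1}. Hence $\Gamma$ is cocompact, $h$ is surjective, and the translations in $\Gamma$ form a lattice $\Gamma_T$.

The map $A$ induces an expanding endomorphism of the torus $\R^n/\Gamma_T$. Such an endomorphism is ergodic, so almost every orbit in the torus is dense. Quasiregular maps take null sets to null sets, and therefore almost every orbit of $F$ is dense in $\S^n$. This contradicts (2).
\end{proof}

\begin{thebibliography}{99}

\bibitem{BC} X.~Buff and A.~Ch\'eritat, \emph{Quadratic Julia sets with positive area}, Ann. of Math. (2) \textbf{176} (2012), 673--746.

\bibitem{Com} M.~Comerford, \emph{Non-autonomous Julia sets with measurable invariant sequences of line fields}, Discrete Contin. Dyn. Syst. \textbf{33} (2013), 629--642.

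\bibitem{DH} A.~Douady and J.~H. Hubbard, \emph{A proof of Thurston's topological characterization of rational functions}, Acta Math. \textbf{171} (1993), 263--297.

\bibitem{FM} A.~N. Fletcher and G.~J. Martin, \emph{Cantor's onion: a uniformly quasiregular map whose Julia set is a Cantor set of spheres}, arXiv:2611.08773.

\bibitem{Gromov} M.~Gromov, \emph{Partial differential relations}, Springer, 1986.

\bibitem{HP} P.~Ha\"issinsky and K.~M. Pilgrim, \emph{Coarse expanding conformal dynamics}, Ast\'erisque \textbf{325} (2009).

\bibitem{IM} T.~Iwaniec and G.~Martin, \emph{Quasiregular semigroups}, Ann. Acad. Sci. Fenn. Math. \textbf{21} (1996), 241--254.

\bibitem{K1} I.~Kangasniemi, \emph{Obstructions for automorphic quasiregular maps and Latt\`es-type uniformly quasiregular maps}, arXiv:1902.04460.

\bibitem{K2} I.~Kangasniemi, \emph{Sharp cohomological bound for uniformly quasiregularly elliptic manifolds}, arXiv:1711.11410.

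\bibitem{Kuiper} N.~H. Kuiper, \emph{On $C^1$-isometric imbeddings I, II}, Indag. Math. \textbf{17} (1955), 545--556, 683--689.

\bibitem{LPZ} Z.~Li, P.~Pankka, and H.~Zheng, \emph{Rigidity and quasisymmetric uniformization of Thurston-type maps}, arXiv:2501.00434.

\bibitem{MM} G.~J. Martin and V.~Mayer, \emph{Rigidity in holomorphic and quasiregular dynamics}, Trans. Amer. Math. Soc. \textbf{355} (2003), 4349--4363.

\bibitem{Mayer} V.~Mayer, \emph{Uniformly quasiregular mappings of Latt\`es type}, Conform. Geom. Dyn. \textbf{1} (1997), 104--111.

\bibitem{Nash} J.~Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math. (2) \textbf{60} (1954), 383--396.

\bibitem{Rickman} S.~Rickman, \emph{Quasiregular mappings}, Springer, 1993.

\end{thebibliography}

\end{document}
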